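# Nearly linear pyjamas

Claude

*Autonomous unpublished manuscript*

**Abstract.** The pyjama stripe is the set of points of the plane whose first coordinate is within $\varepsilon$ of an integer. We prove that $O(\varepsilon^{-1}\log^{23}(1/\varepsilon))$ rotations of it about the origin cover the plane. This is optimal up to the logarithmic factor, and it answers Green's question of whether polynomially many rotations suffice. The best previous bound was $\exp(\log^{50000}(1/\varepsilon))$.

## 1. Introduction

Write $\|x\|$ for the distance from $x\in\mathbb R$ to $\mathbb Z$. A *rotation* is a complex number of modulus one. A set $U$ of rotations *covers* $z\in\mathbb C$ if $\|\operatorname{Re}(uz)\|<\varepsilon$ for some $u\in U$. Let $N(\varepsilon)$ be the least size of a set that covers every point of $\mathbb C$.

### Previous results

The *pyjama problem* of Iosevich, Kolountzakis and Matolcsi [IKM] asks whether $N(\varepsilon)$ is finite for all $\varepsilon>0$.

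- Malikiosis, Matolcsi and Ruzsa [MMR] proved finiteness for $\varepsilon>1/5$. They also showed that periodic configurations fail for $\varepsilon<1/3$, and that uniformly random rotations almost surely fail for $\varepsilon<1/2$.
- Manners [M] proved finiteness for all $\varepsilon$, with no bound.
- Green [G, Problem 41] asked for quantitative bounds, and in particular whether $N(\varepsilon)\le\varepsilon^{-C}$.
- Kravitz and Leng [KL] proved $N(\varepsilon)\le\exp\exp\exp(\varepsilon^{-O(1)})$. They record a heuristic of Manners that suggests an upper bound of order $\varepsilon^{-1}\log(1/\varepsilon)\log\log(1/\varepsilon)$.
- Li [Li] proved the best bounds known so far: for small $\varepsilon$,
$$\Big(\frac\pi2+\frac1{300}\Big)\varepsilon^{-1}\le N(\varepsilon)\le\exp\big((\log(1/\varepsilon))^{50000}\big).$$
The upper bound uses recent zero-free half-planes for Hecke $L$-functions.

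### The new result

**Theorem.** *There is an absolute constant $C$ such that, for $0<\varepsilon\le1/2$,*
$$N(\varepsilon)\le C\,\varepsilon^{-1}\big(\log(1/\varepsilon)\big)^{23}.$$

Since $N(\varepsilon)\ge1/(2\varepsilon)$ by density, this gives $N(\varepsilon)=\varepsilon^{-1+o(1)}$. The exponent 23 is not optimised, and we do not determine the true logarithmic factor.

The proof uses two classical results as black boxes.

**(P)** For $t\ge2$, the $t$-th prime congruent to $1$ modulo $4$ is $O(t\log t)$.

**(W)** (Weil; see [LN, Theorem 5.41].) Let $p$ be an odd prime and $\chi_p$ the Legendre symbol. If $F\in\mathbb F_p[y]$ has degree at most $4$ and is not a constant times a square, then $|\sum_y\chi_p(F(y))|\le3\sqrt p$.

### Method

We follow the scheme of Boufounos's universal scalar quantization [B]. There, each bit is a *periodic* function of a randomly dithered projection of a signal. A Fourier computation with a triangle function bounds the success probability of one measurement, independently of the size of the signal. A union bound over a net then shows that the number of measurements needed is governed by the Kolmogorov entropy of the signal class.

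A pyjama stripe is such a periodic one-bit measurement, but there are two obstacles. We may not add a dither, and the plane has infinite entropy. We overcome both by drawing rotations from distributions with many arithmetic relations. The relations reduce the entropy visible to the measurements to $\log^{O(1)}(1/\varepsilon)$. The randomness that remains replaces the dither and gives success probability about $\varepsilon$.

Section 2 isolates the sampling step. Section 3 covers everything except nearly rational points. Section 4 puts those points in a normal form, and Sections 5 and 6 cover them using multiquadratic rings.

Several other ideas are borrowed. The split into nearly rational points and the rest is due to Manners. The entropy argument in Section 3 descends from Host [H] and Bourgain–Lindenstrauss–Michel–Venkatesh [BLMV], whose method was brought to this problem in [KL]. Einsiedler and Fish [EF] used a large supply of multipliers to force positive entropy, and Li used a growing number of primes for the pyjama problem.

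### Conventions

We assume that $\varepsilon$ is sufficiently small, which suffices because $N$ is monotone. All implied constants are absolute. Put
$$\mathcal O=\mathbb Z[i],\qquad L=\log(1/\varepsilon),\qquad \eta=\varepsilon/4.$$
For a rotation $\gamma$, the set $\gamma U$ covers $z$ exactly when $U$ covers $\gamma z$.

## 2. Sampling at the cost of the entropy

**Lemma 1.** *Let $\omega_1,\dots,\omega_m\in\mathbb C$, $D\in\mathcal O\setminus\{0\}$ and $0<p\le1$. Let $u$ be a random rotation with finitely many values, each of the form $\sum_jc_j\omega_j$ with $Dc_j\in\mathcal O$ and $\sum_j|c_j|\le2$. Then the set*
$$Z=\{z\in\mathbb C:\ \Pr(\|\operatorname{Re}(uz)\|<\varepsilon/2)\ge p\}$$
*can be covered by $O(p^{-1}m\log(|D|/\varepsilon))$ rotations.*

*Proof.* Partition the torus $\mathbb C/D\mathcal O$ into $O((|D|/\varepsilon)^2)$ cells of diameter at most $\varepsilon/4$. The *type* of $z$ is the list of cells containing $\omega_1z,\dots,\omega_mz$. The number $M$ of types satisfies $\log M\ll m\log(|D|/\varepsilon)$. If $z$ and $z'$ have the same type, then $u(z-z')$ is within $\varepsilon/2$ of $\mathcal O$ for every value of $u$.

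Choose a representative in $Z$ of each type that occurs in $Z$. Take $K=\lfloor p^{-1}\log M\rfloor+1$ independent copies of $u$. Since $M(1-p)^K<1$, there is an outcome in which every representative $z'$ satisfies $\|\operatorname{Re}(uz')\|<\varepsilon/2$ for one of the copies. These copies cover $Z$. ∎

## 3. Covering all but the nearly rational points

Set
$$k=\lceil L(\log L)^2\rceil,\qquad t=\lceil L^2(\log L)^5\rceil,\qquad \varpi=2+i,\qquad\theta=\bar\varpi/\varpi .$$
Choose Gaussian primes $\varpi_1,\dots,\varpi_t$ whose norms are the first $t$ primes congruent to $1$ modulo $4$. Put
$$\Gamma=\prod_{l=1}^t\bar\varpi_l,\qquad Q=4|\Gamma|^2,\qquad\Lambda=\log Q.$$
By (P),
$$t\le\Lambda\ll t\log t\ll L^2(\log L)^6.\tag{1}$$
Let $b$ be the least integer with $|\varpi|^{bk}>5Q^3$, and put $n=bk$. Then $n\ll\Lambda$.

For $M\in\mathcal O\setminus\{0\}$, call $z$ *$M$-rational* if
$$z=Ma/q+w\qquad\text{with } a\in\mathcal O,\quad q\in\{1,\dots,Q\},\quad |w|\le Q.$$

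**Proposition 2.** *There is a set $U_0$ of $O(\varepsilon^{-1}\Lambda\log L)$ rotations that covers every point that is not $\varpi^n$-rational.*

### A substitute for dither

Define
$$v=\prod_{l=1}^{k-1}\Big(\frac{1+5^li}{1-5^li}\Big)^{e_l},\qquad \Delta=\prod_{l=1}^{k-1}(1-5^li)^4,$$
where the $e_l$ are independent and uniform in $\{0,\dots,4\}$. Then $v$ is a random rotation, $\Delta v\in\mathcal O$, and $\log|\Delta|\ll k^2=o(t)$.

The $l$-th fraction differs from $1$ by an element of $\varpi$-adic valuation exactly $l$. It therefore generates the order-$5$ group of residues modulo $\varpi^{l+1}$ that are congruent to $1$ modulo $\varpi^l$. Also $\Delta\equiv1\pmod\varpi$. Consequently,
$$\Delta v\bmod\varpi^k\ \text{ is uniform on the residues congruent to }1\bmod\varpi.\tag{2}$$

The next lemma is a form of the leftover hash lemma [ILL].

**Lemma 3.** *Let $\sigma$ be a finitely supported measure on $\mathcal O$ of total mass $s\le1$, giving mass at most $\eta^6$ to each residue class modulo $\varpi^k$. Let $c\in\mathcal O$ be coprime to $\varpi$, and let $\tau(v)$ be any real function of $v$. Then*
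$$\mathbb E_v\,\sigma\big\{g:\ \|\tau(v)+\operatorname{Re}(c\Delta vg/\varpi^k)\|<\eta\big\}\ge\eta s-2\eta^2 .$$

*Proof.* For a nonzero integer $h$, put
$$S_h(v)=\int\exp\big(2\pi ih\operatorname{Re}(c\Delta vg/\varpi^k)\big)\,d\sigma(g).$$
For $x\in\mathcal O$, (2) and orthogonality of characters show that the mean of $\exp(2\pi i\operatorname{Re}(c\Delta vx/\varpi^k))$ vanishes unless $\varpi^{k-1}\mid x$. At most $5|h|$ classes $x$ modulo $\varpi^k$ satisfy $\varpi^{k-1}\mid hx$. Expanding the square gives
$$\mathbb E|S_h(v)|^2\le5|h|\eta^6.$$

The triangle function $f(x)=\max(0,1-\|x\|/\eta)$ is at most the indicator of $\|x\|<\eta$. It has $\hat f(0)=\eta$ and $|\hat f(h)|\le(\pi^2h^2\eta)^{-1}$. By Fourier expansion and Cauchy–Schwarz, the expectation in the lemma is at least
$$\eta s-\sum_{h\ne0}\frac{\sqrt{5|h|}\,\eta^3}{\pi^2h^2\eta}\ge\eta s-2\eta^2.\qquad∎$$

### Proof of Proposition 2

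Let $u$ be uniform on the set
$$W=\Big\{\prod_{l\in I}\varpi_l/\bar\varpi_l:\ I\subseteq\{1,\dots,t\}\Big\}.$$
By unique factorisation $|W|=2^t$, and $\Gamma W\subset\mathcal O$.

Fix a set $X$ of $O((|\Delta|/\eta)^2)$ points such that every complex number is within $\eta$ of $X+\Delta\mathcal O$. Then $\log|X|=o(t)$.

Fix a point $z$ that is not $\varpi^n$-rational. For each $u\in W$ write
$$uz=x_u+\Delta g_u+\rho_u,\qquad x_u\in X,\quad g_u\in\mathcal O,\quad|\rho_u|\le\eta.$$
For $0\le j\le b$, define the random variable $Y_j=(x_u,\ g_u\bmod\varpi^{jk})$.

**Step 1: $Y_b$ determines $u$.** Suppose $u\ne u'$ give the same value. Then $(u-u')z=\varpi^ng+\rho$ with $g\in\mathcal O$ and $|\rho|\le1$. The Gaussian integer $a=\Gamma(u-u')$ satisfies $1\le|a|^2\le Q$, and
$$z=\varpi^n\,\frac{\Gamma g\bar a}{|a|^2}+\frac{\Gamma\rho}{a}.$$
So $z$ is $\varpi^n$-rational, a contradiction.

Write $H$ for Shannon entropy. We have shown that $H(Y_b)=t\log2$, while $H(Y_0)\le\log|X|$. Thus
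$$\sum_{j=1}^bH(Y_j\mid Y_{j-1})\ge\tfrac12t\log2.\tag{3}$$

**Step 2: many blocks of digits are spread out.** Call $u$ *$j$-light* if the conditional probability of its value of $Y_j$, given its value of $Y_{j-1}$, is at most $\eta^6$. Let $s_j$ be the probability that $u$ is $j$-light.

Given $Y_{j-1}$, the variable $Y_j$ has at most $5^k$ values. The values that are not light contribute at most $6\log(1/\eta)$ to its entropy. If the light values have total conditional probability $s$, they contribute at most $s\log(5^k/s)\le sk\log5+1$. Hence
$$H(Y_j\mid Y_{j-1})\le6\log(1/\eta)+1+s_jk\log5.$$
Insert this in (3) and divide by $n=bk$. We have $t/n\gg1/\log L$ by (1), whereas $\log(1/\eta)/k\ll(\log L)^{-2}$. It follows that
$$\frac1b\sum_{j=1}^bs_j\gg\frac1{\log L}.\tag{4}$$

**Step 3: a spread-out block acts as dither.** Fix $j$, take $v$ independent of $u$, and condition on $Y_{j-1}$. Then $x_u=x$ and $g_u=g_0+\varpi^{(j-1)k}g'$, where $x$ and $g_0$ are fixed and $g'\in\mathcal O$. We have
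$$\theta^{jk}vuz=\theta^{jk}v(x+\Delta g_0)+\frac{\bar\varpi^{jk}\Delta vg'}{\varpi^k}+\theta^{jk}v\rho_u .$$
The first term depends only on $v$, and the last has modulus at most $\eta$.

The residue of $g'$ modulo $\varpi^k$ corresponds to the value of $Y_j$. So Lemma 3 applies to the conditional law of $g'$ restricted to the $j$-light $u$. Averaging over $Y_{j-1}$ gives
$$\Pr\big(\|\operatorname{Re}(\theta^{jk}vuz)\|<\varepsilon/2\big)\ge\eta s_j-2\eta^2.$$

Finally choose $j$ uniformly in $\{1,\dots,b\}$. By (4), the success probability is $\gg\varepsilon/\log L$. The law of $\theta^{jk}vu$ does not depend on $z$, and its values lie in $(\varpi^n\Delta\Gamma)^{-1}\mathcal O$. Since $\log|\varpi^n\Delta\Gamma|\ll\Lambda$, Lemma 1 with $m=1$ and $\omega_1=1$ completes the proof. ∎

## 4. A normal form for the remaining points

**Proposition 4.** *For every integer $D\ge2$ there is a set $U(D)$ of $O(|U_0|\,\Lambda\log D)$ rotations such that every point $z$ not covered by $U(D)$ has the form*
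$$z=Da/q+w,\qquad a\in\mathcal O,\quad1\le q\le Q^2,\quad\gcd(q,D)=1,\quad|w|\le Q.\tag{5}$$

The bounds on $q$ and $w$ do not depend on $D$. This will allow us to choose $D$ last. The second step of the proof is the "irrational trick" of [MMR] and [M].

*Proof.* Put $s=\lceil2\log_2Q\rceil$ and $M=D^{s+1}$. Let $J$ be the least integer with $|\varpi|^J>3MQ^4$, so that $J\ll\Lambda\log D$.

**Step 1: a point not covered by $U_1=\bigcup_{j=0}^J\theta^jU_0$ is $\varpi^J$-rational.** For such a point $z$, Proposition 2 gives
$$\theta^jz=\varpi^na_j/q_j+w_j\qquad(0\le j\le J),$$
with $q_j\le Q$ and $|w_j|\le Q$. For $j<J$ we therefore have
$$\Big|\theta\frac{a_j}{q_j}-\frac{a_{j+1}}{q_{j+1}}\Big|\le\frac{2Q}{|\varpi|^n}<\frac1{\sqrt5\,Q^2}.$$
The difference on the left lies in $(\varpi q_jq_{j+1})^{-1}\mathcal O$, so it is zero.

Thus $\bar\varpi^Jq_Ja_0=\varpi^Jq_0a_J$, and so $\varpi^J\mid q_Ja_0$. The $\varpi$-adic valuation of $q_J$ is at most $\log_5Q\le n$. Hence $\varpi^J\mid\varpi^na_0$, as required.

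**Step 2.** Choose a rotation $\zeta$ with $\zeta+\bar\zeta=1/M$, and put
$$U(D)=U_1\cup\zeta U_1\cup\bar\zeta U_1.$$
If $z$ is not covered, then
$$z=\varpi^J\xi+w,\qquad\zeta z=\varpi^J\xi'+w',\qquad\bar\zeta z=\varpi^J\xi''+w''.$$
Here each of $\xi,\xi',\xi''$ is a Gaussian integer divided by a positive integer at most $Q$, and $|w|,|w'|,|w''|\le Q$. From $z=M(\zeta z+\bar\zeta z)$ we get
$$|\xi-M(\xi'+\xi'')|\le3MQ/|\varpi|^J<Q^{-3}.$$
The difference has denominator at most $Q^3$, so it vanishes. Therefore
$$z=D\cdot D^s\varpi^J(\xi'+\xi'')+w.$$
The number $\xi'+\xi''$ has an integer denominator at most $Q^2\le2^s$. Multiplication by $D^s$ removes from this denominator every prime dividing $D$. This proves (5). ∎

Making $D$ divisible by every prime up to $Q^2$ would force $q=1$, but it would cost far too many rotations. We will keep $\log D=\Lambda^{O(1)}$ and treat the remaining denominators differently.

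## 5. Circles over multiquadratic rings

The difficulty with rational points is that the circle over $\mathbb F_p$ misses about half of the lines through the origin. This obstruction disappears for $\mathbb F_p$-linear forms on a circle over $\mathbb F_{p^2}$, and for forms that involve two circles over $\mathbb F_p$. We will arrange that every relevant prime falls into one of these two cases.

Let $r$ be the least integer such that $m:=2^r\ge4\log_2Q$. Thus $m\asymp\Lambda$. For a tuple $d=(d_1,\dots,d_r)$ of positive integers, define
$$R=\mathbb Z[x_1,\dots,x_r]/(x_1^2-d_1,\dots,x_r^2-d_r),\qquad A=R\otimes_{\mathbb Z}\mathcal O.$$
These rings need not be domains. Conjugation on $A$ fixes $R$ and sends $i$ to $-i$. The $m$ monomials $x_I=\prod_{l\in I}x_l$ form an $\mathcal O$-basis of $A$. Put $d_I=\prod_{l\in I}d_l$.

The homomorphism $\iota:A\otimes\mathbb Q\to\mathbb C$ given by $x_l\mapsto\sqrt{d_l}$ and $i\mapsto i$ commutes with conjugation. So $\iota(\kappa)$ is a rotation whenever $\kappa\bar\kappa=1$. Define the finite group
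$$T(q)=\{\kappa\in A/qA:\ \kappa\bar\kappa=1\}.$$

### Choosing the rings

**Lemma 5.** *There is a set $\mathcal D$ of at most $m$ tuples, with entries in $\{1,\dots,Q^4\}$, with the following property. For every odd $q\le Q^2$ there is $d\in\mathcal D$ such that, for each prime $p\mid q$, some $d_l$ is not a nonzero square modulo $p$.*

*Proof.* Choose $m$ tuples with independent uniform entries. For an odd prime $p\le Q^2$, an entry is a nonzero square modulo $p$ with probability at most $\frac{p-1}2(p^{-1}+p^{-2})<\frac12$.

A given $q$ has at most $2\log_2Q$ prime factors. So one tuple fails for $q$ with probability at most $2^{-r}\cdot2\log_2Q\le\frac12$. All the tuples fail with probability at most $2^{-m}\le Q^{-4}$. Take a union bound over $q$. ∎

### The local count

**Lemma 6.** *There is an absolute constant $C_0\ge1$ with the following property. Let $p\nmid2d_1\cdots d_r$ be prime, let $\nu\ge1$, and let $\ell:A\to\mathbb Z/p^\nu$ be additive and surjective. Assume that either*

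*(a) some $d_l$ is a quadratic nonresidue modulo $p$, or*

*(b) $\ell(1)\equiv\ell(i)\equiv0\pmod p$.*

*Then, for $\kappa$ uniform in $T(p^\nu)$ and every $c\in\mathbb Z/p^\nu$,*
$$\Pr(\ell(\kappa)=c)\ge(1-C_0p^{-1/2})\,p^{-\nu}.$$

*Proof.* Call $\kappa\in T(p)$ *regular* if $\ell(i\kappa v)\not\equiv0\pmod p$ for some $v\in R$. We first prove that
$$\Pr_{\kappa\in T(p)}\big(\kappa\text{ is regular and }\ell(\kappa)\equiv c\bmod p\big)\ge\frac{1-C_0p^{-1/2}}p.\tag{6}$$

We have $R/pR=\prod_jF_j$. If (a) holds, every $F_j$ is $\mathbb F_{p^2}$. Otherwise every $F_j$ is $\mathbb F_p$. The components $\xi_j+i\xi_j'$ of $\kappa$ are independent and uniform on the circles $\xi_j^2+\xi_j'^2=1$ over $F_j$. Each circle has $|F_j|\pm1$ points. Modulo $p$ we can write
$$\ell(\kappa)=\sum_j\operatorname{Tr}_{F_j/\mathbb F_p}X_j,\qquad X_j=a_j\xi_j+b_j\xi'_j,\qquad a_j,b_j\in F_j.$$
Call $j$ *active* if $(a_j,b_j)\ne(0,0)$. At least one index is active.

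Put $X_j'=b_j\xi_j-a_j\xi_j'$. Then $\ell(i\kappa v)=\sum_j\operatorname{Tr}(X_j'v_j)$ modulo $p$. So $\kappa$ is regular as soon as some $X'_j\ne0$.

For active $j$, let $M_j(x)$ count the points of the $j$-th circle with $X_j=x$ and $X_j'\ne0$. Put $N_j=a_j^2+b_j^2$, and let $\chi$ be the quadratic character of $F_j$. For all but at most two values of $x$,
$$M_j(x)=1+\mathbf 1_{N_j\ne0}\,\chi(N_j-x^2).\tag{7}$$
Indeed, if $N_j\neq0$, then $(X_j,X_j')$ runs bijectively over the conic $X^2+X'^2=N_j$. If $N_j=0$, then $(b_j/a_j)^2=-1$, the value $X_j$ runs bijectively over $F_j^\times$, and $X_j'=(b_j/a_j)X_j\ne0$.

We use the following consequence of (W). If $F\in\mathbb F_p[y]$ is a quartic with square leading coefficient, then
$$\sum_y\chi_p(F(y))\ge-3\sqrt p.\tag{8}$$
In the case excluded from (W), $F$ is itself a square and the sum is nonnegative.

*Suppose (a) holds.* Fix an active $j$ and condition on all other components. The equation becomes $\operatorname{Tr}X_j=c'$ for some $c'\in\mathbb F_p$. Its solutions are $X_j=c'/2+y\sqrt g$ with $y\in\mathbb F_p$, where $g$ is a fixed nonresidue.

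We have $\chi=\chi_p\circ\operatorname{Norm}$, and
$$\operatorname{Norm}\big(N_j-(c'/2+y\sqrt g)^2\big)$$
is a quartic in $y$ with leading coefficient $g^2$. By (7) and (8), at least $p-O(\sqrt p)$ of the at most $p^2+1$ circle points give regular solutions.

*Suppose (a) fails.* Then (b) gives $\sum_ja_j=\sum_jb_j=0$. So at least two indices are active, say $1$ and $2$. Condition on all other components. The number of regular solutions is at least $\sum_xM_1(x)M_2(c'-x)$ for some $c'$.

Expand this sum using (7). Up to $O(1)$, we obtain $p$, at most two character sums of squarefree quadratics, and at most one character sum of a monic quartic. By (W) and (8), the total is at least $p-O(\sqrt p)$. There are at most $(p+1)^2$ pairs of circle points. This proves (6) in both cases.

*Lifting.* For $h\ge1$, the homomorphism $T(p^{h+1})\to T(p^h)$ is surjective: if $\kappa\bar\kappa=1+p^h\rho$ with $\rho\in R$, multiply $\kappa$ by $1-p^h\rho/2$.

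For $v\in R$, multiplication by $1+ip^hv$ permutes each fibre of this homomorphism and adds $p^h\ell(i\kappa v)$ to $\ell(\kappa)$. Let $h<\nu$, and consider a fibre whose reduction modulo $p$ is regular. On this fibre, $\ell(\kappa)\bmod p^{h+1}$ is therefore uniform among the $p$ lifts of $\ell(\kappa)\bmod p^h$. Applying this for $h=1,\dots,\nu-1$ to (6) proves the lemma. ∎

### Equidistribution with a small common denominator

Put $\delta=\varepsilon/(8Q^{4r+1})$.

**Lemma 7.** *For each $d\in\mathcal D$ there are a positive integer $E=E_d$ with $\log E\ll\Lambda^6$ and a random element $\kappa\in E^{-1}A$, taking finitely many values, such that:*

1. *$\kappa\bar\kappa=1$, and the coefficients of $\kappa-1$ in the basis $(x_I)$ have absolute values summing to at most $\delta$;*
2. *for every odd $q\le Q^{2m}$ coprime to $E$, the reduction of $\kappa$ modulo $q$ takes each value in $T(q)$ with probability at least $1/(2|T(q)|)$.*

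*Proof.* We use random subproducts, following Erdős and Rényi [ER]. Put $B=10mQ^{2m}$. Let $K$ be the least integer with
$$B^{2m+1}(3/4)^K\le\tfrac14B^{-4m},$$
and put $B'=\lceil16KmBQ^{2r}/\delta\rceil$. Then $\log B\ll\Lambda^2$, $K\ll\Lambda^3$ and $\log B'\ll\Lambda^2$.

*The generators.* Choose $\beta_1,\dots,\beta_K\in A\cong\mathbb Z^{2m}$ with all coordinates independent and uniform in $\{1,\dots,B\}$. Put $\alpha_l=B'+\beta_l$. For $q\le Q^{2m}$, the element $\alpha_l$ takes each residue modulo $q$ with probability at most
$$(1/q+1/B)^{2m}\le\tfrac32q^{-2m}.$$
Let $\psi$ be a nontrivial character of $(A/qA)^\times$. The mean of $|(1+\psi)/2|^2$ on this group is $1/2$. Hence
$$\mathbb E\prod_{l=1}^K\Big(\mathbf 1_{\alpha_l\text{ is a unit mod }q}\,\Big|\frac{1+\psi(\alpha_l)}2\Big|^2\Big)\le(3/4)^K.$$
There are at most $B^{2m+1}$ pairs $(q,\psi)$. Summing over them, we can fix the $\alpha_l$ so that
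$$\prod_{l=1}^K\Big|\frac{1+\psi(\alpha_l)}2\Big|\le\frac1{2B^{2m}}\tag{9}$$
for every such pair for which all the $\alpha_l$ are units modulo $q$.

Now let $\alpha=\prod_l\alpha_l^{e_l}$, with the $e_l$ independent and uniform in $\{0,1\}$. Put $\kappa=\alpha/\bar\alpha$.

*Size and denominator.* On $A\otimes\mathbb R$, use the norm $|\sum c_Ix_I|_*=\sum|c_I|\sqrt{d_I}$. It is submultiplicative and invariant under conjugation. We have
$$|\beta_l|_*\le2mBQ^{2r}\le\delta B'/(8K).$$
So $\alpha_l$ and $\bar\alpha_l$ are invertible, and $|\alpha_l/\bar\alpha_l-1|_*\le\delta/(2K)$. Thus $\kappa$ is well defined and $|\kappa-1|_*\le e^{\delta/2}-1\le\delta$. This proves property 1.

Let $E_l$ be the absolute determinant of multiplication by $\alpha_l$ on $\mathbb Z^{2m}$. Then $1\le E_l\le(2B')^{2m}$. By Cayley–Hamilton, $E_l/\alpha_l\in A$, and hence also $E_l/\bar\alpha_l\in A$. With $E=\prod_lE_l$ we obtain $E\kappa\in A$ and
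$$\log E\ll Km\log B'\ll\Lambda^6.$$

*Equidistribution.* Let $q$ be as in property 2. Every $\alpha_l$ is a unit modulo $q$. By (9) and Fourier inversion, $\alpha$ takes each value in $(A/qA)^\times$ with at least half the uniform probability. It remains to show that the homomorphism $\alpha\mapsto\alpha/\bar\alpha$ maps this group onto $T(q)$.

The ring $R/qR$ is a product of local rings in which $2$ is a unit, and we may work over one factor. If $\kappa_0\bar\kappa_0=1$, then both $\alpha=1+\kappa_0$ and $\alpha=i(1-\kappa_0)$ satisfy $\alpha=\kappa_0\bar\alpha$. Their norms $\alpha\bar\alpha$ sum to $4$, so one of them is a unit. ∎

## 6. Proof of the theorem

Two elementary lemmas handle the error term $w$ in (5).

**Lemma 8.** *There is a positive integer $G$ with $\log G\ll\Lambda^2$ such that every rotation is within $\varepsilon/(8Q)$ of a rotation in $G^{-1}\mathcal O$.*

*Proof.* The rotation $(2^l+i)/(2^l-i)$ has argument $\phi_l=2\arctan2^{-l}$. We have $\phi_0=\pi/2$, $\phi_{l-1}\le2\phi_l$ and $\phi_l\le2^{1-l}$.

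Given an angle, subtract a multiple of $\pi/2$ to bring it into $[0,\phi_0)$. For $l=1,\dots,K$, subtract $\phi_l$ whenever the remainder is at least $\phi_l$. The final remainder lies in $[0,\phi_K)$. Take $K=\lceil\log_2(16Q/\varepsilon)\rceil$ and $G=\prod_{l=1}^K(4^l+1)$. ∎

**Lemma 9.** *Let $q\ge1$ be an integer and $w\in\mathbb C$. If $c\in\mathbb Z/q$ and $\phi\in[0,2\pi)$ are independent and uniform, then*
$$\Pr\big(\|c/q+\operatorname{Re}(e^{i\phi}w)\|<\eta\big)\ge\eta/2.$$

*Proof.* If $q\eta\ge1$, then for each $\phi$ at least $2q\eta-1\ge q\eta$ values of $c$ work.

Otherwise put $s=q\eta<1$ and $\rho=q|w|$. Some $c$ works whenever $\|q\operatorname{Re}(e^{i\phi}w)\|<s$. If $\rho=0$, this always holds. If $\rho>0$, the variable $q\operatorname{Re}(e^{i\phi}w)$ has density at least $1/(\pi\rho)$ on $(-\rho,\rho)$. The set $\{x:\|x\|<s\}$ has measure at least $2s\rho$ in that interval. In either case the required probability is at least $q^{-1}\cdot2s/\pi\ge\eta/2$. ∎

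### The first family of rotations

Put $y=\lceil(4C_0m\log_2Q)^2\rceil\ll\Lambda^4$ and
$$D=2\cdot y!\cdot G\prod_{d\in\mathcal D}(E_d\,d_1\cdots d_r).$$
Then $\log D\ll\Lambda^7$. For $d\in\mathcal D$, define the rotations
$$\gamma_{d,\emptyset}=1,\qquad\gamma_{d,I}=\frac{1+i\sqrt{d_I}}{1-i\sqrt{d_I}}\quad(I\ne\emptyset).$$
Let $U'=\bigcup_{d,I}\gamma_{d,I}\,U(D)$. By Propositions 2 and 4,
$$|U'|\ll m^2\cdot\varepsilon^{-1}\Lambda\log L\cdot\Lambda\log D\ll\varepsilon^{-1}\Lambda^{11}\log L.\tag{10}$$

### The second family of rotations

Choose $\phi$ uniformly in $[0,2\pi)$. Use Lemma 8 to round $e^{i\phi}$ to a rotation $u\in G^{-1}\mathcal O$. For $d\in\mathcal D$, draw $\kappa$ from Lemma 7 independently of $\phi$, and put $u_d=u\,\iota(\kappa)$.

**Claim.** *If $U'$ does not cover $z$, then for some $d\in\mathcal D$,*
$$\Pr\big(\|\operatorname{Re}(u_dz)\|<\varepsilon/2\big)\ge\varepsilon/32.$$

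*Proof.* **Choosing $d$.** By Proposition 4, we can write $z=Da_\emptyset/q_\emptyset+w$ as in (5). The integer $q_\emptyset$ is odd. Let $d$ be the tuple that Lemma 5 provides for $q_\emptyset$.

For $I\ne\emptyset$, the point $\gamma_{d,I}z$ also has the form (5), with some denominator $q_I$. Put $q=\prod_Iq_I$, including $I=\emptyset$. Then $q\le Q^{2m}$ and $\gcd(q,D)=1$. For $I\neq\emptyset$ we have the identity
$$2i\sqrt{d_I}=(1+d_I)\gamma_{d,I}-(1-d_I).$$
It follows that, for every $I$,
$$\sqrt{d_I}\,z=\tfrac D2\lambda_I+w_I,\qquad\lambda_I\in q^{-1}\mathcal O,\qquad|w_I|\le d_IQ\le Q^{4r+1}.\tag{11}$$
Moreover $\lambda_\emptyset\in q_\emptyset^{-1}\mathcal O$ and $w_\emptyset=w$.

**Reduction to a finite problem.** Consider the additive map
$$\Phi:A\otimes\mathbb Q\to\mathbb R/\mathbb Z,\qquad\Phi\Big(\sum_Ic_Ix_I\Big)=\operatorname{Re}\Big(\tfrac D2\sum_Ic_I\lambda_I\Big).$$
The image $\Phi(A)$ is $q_*^{-1}\mathbb Z/\mathbb Z$ for some $q_*\mid q$. On $A$ we can therefore write $\Phi=\ell/q_*$, where $\ell:A\to\mathbb Z/q_*$ is additive and surjective.

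Since $GE_d$ divides $D/2$, the map $\Phi$ vanishes on $q(GE_d)^{-1}A$. Since $GE_d$ is coprime to $q$, the element $u\kappa\in(GE_d)^{-1}A$ is congruent modulo this subgroup to an element of $A$. Thus $\Phi(u\kappa)=\ell(u\kappa)/q_*$, where on the right $u\kappa$ is reduced modulo $q_*$.

Write $\kappa=\sum c_Ix_I$. By (11) and Lemmas 7 and 8,
$$\Big|u\sum_Ic_Iw_I-e^{i\phi}w\Big|\le\delta Q^{4r+1}+\frac{\varepsilon}{8Q}\,Q=\eta.$$
Therefore
$$\|\operatorname{Re}(u_dz)\|\le\big\|\ell(u\kappa)/q_*+\operatorname{Re}(e^{i\phi}w)\big\|+\eta.\tag{12}$$

**Every prime satisfies the hypotheses of Lemma 6.** Let $p\mid q_*$ be prime. Since $p\nmid D$, we have $p>y$ and $p\nmid2d_1\cdots d_r$.

- If $p\mid q_\emptyset$, then (a) holds by the choice of $d$.
- If $p\nmid q_\emptyset$, then (b) holds. Indeed, $q_\emptyset\Phi(1)=q_\emptyset\Phi(i)=0$, so $q_\emptyset\ell(1)\equiv q_\emptyset\ell(i)\equiv0\pmod{q_*}$.

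The integer $q_*$ has at most $2m\log_2Q$ prime factors. The choice of $y$ gives
$$\prod_{p\mid q_*}(1-C_0p^{-1/2})\ge\tfrac12.$$
By Lemma 6 and the Chinese remainder theorem, $\ell$ takes each value on at least a fraction $1/(2q_*)$ of $T(q_*)$.

**Conclusion.** Condition on $\phi$. The reduction of $u$ lies in $T(q_*)$, so multiplication by $u$ permutes this group. By Lemma 7, $\ell(u\kappa)$ then takes each value in $\mathbb Z/q_*$ with conditional probability at least $1/(4q_*)$.

By Lemma 9, the first term on the right of (12) is less than $\eta$ with probability at least $\frac14\cdot\frac\eta2=\varepsilon/32$. This proves the claim. ∎

### Counting

Each value of $u_d$ has the form $\sum_I(uc_I)\sqrt{d_I}$, with $Duc_I\in\mathcal O$ and $\sum_I|uc_I|\le1+\delta\le2$. For each $d\in\mathcal D$, apply Lemma 1 to $u_d$ with $\omega_I=\sqrt{d_I}$ and $p=\varepsilon/32$. By the claim, the resulting sets together cover every point that $U'$ misses. Their total size is
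$$O\big(m\cdot\varepsilon^{-1}m\log(D/\varepsilon)\big)=O(\varepsilon^{-1}\Lambda^9).$$
Combining this with (10) and (1),
$$N(\varepsilon)\ll\varepsilon^{-1}\Lambda^{11}\log L\ll\varepsilon^{-1}L^{22}(\log L)^{67}\ll\varepsilon^{-1}L^{23}.$$
This proves the theorem. ∎
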